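\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\co{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\fa{\mathfrak{a}}
\def\fp{\mathfrak{p}}
\def\bt{\mathbf{t}}
\def\be{\mathbf{e}}
\def\Qb{\overline{\mathbb{Q}}}
\def\PP{\mathbb{P}}
\def\NN{\mathbb{N}}
\def\Gm{\mathbb{G}_{\mathrm m}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{Runge's theorem with an additive condition for divisors of positive Kodaira--Iitaka dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the complement of $r$ prime divisors of positive Kodaira--Iitaka dimension, at most $m$ of which pass through any point. Levin showed that points integral outside $s$ varying places lie in a computable proper closed subset if $r>ms$. We replace this condition by one of the form $r>s+c$, with $c$ depending only on $m$. For $m=2$ we obtain the best possible value $c=2$. For divisors that intersect properly we obtain $c=200m$, which is best possible up to the numerical factor. In general, we show that the best value lies between $\lfloor m^2/4\rfloor$ and $370m^3$. The proof combines Runge's method with Faltings' product theorem.
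\end{abstract}

\section{Introduction}
Most finiteness theorems for integral points give no way of finding the points. The effective ones usually give bounds that depend on the number field and on the places where denominators are allowed. The method of Runge \cite{Run} has neither defect, but it restricts the number of places. For curves it takes the following form \cite{Bom}.

\begin{theorem}[Bombieri, Sprind\v{z}uk]
Let $\phi$ be a nonconstant function on a nonsingular projective curve $C$ over a number field $K$. Let $L$ run through the finite extensions of $K$, and $S$ through the sets of places of $L$, containing the archimedean ones, such that $|S|$ is less than the number of Galois orbits of poles of $\phi$ over $L$. Altogether there are only finitely many $P\in C(L)$ with $\phi(P)\in\co_{L,S}$, and they can be computed.
\end{theorem}

Levin \cite{Lev} extended this to all dimensions. Suppose that there are $r$ divisors at infinity, at most $m$ through any point, and that each supports the poles of a nonconstant function. He proved that the integral points are effectively degenerate when $r>m|S|$.

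This condition has since been relaxed under further hypotheses. Le Fourn \cite{LF1} lowers $m$ for points that stay away from a given closed set. Levin \cite{Lev2}, Le Fourn \cite{LF2} and Mello \cite{Mel} use linear forms in logarithms to lower the coefficient of $|S|$, typically by one, with bounds that depend on $L$ and $S$. Levin and Wang \cite{LW} and Garcia-Fritz and Pasten \cite{GP} treat the case where $|S|=1$ and $r$ equals the dimension. Mello also reports a recent preprint claiming an effective form of Vojta's conjecture. The bounds he describes grow with the primes in $S$, and we make no use of that work.

An additive condition is suggested by Habegger's bounded height theorem \cite{Hab}. If the divisors are linearly equivalent, they map their complement to $\Gm^{r-1}$, and $S$-integral points land essentially in algebraic subgroups of codimension $r-|S|$. Habegger's theorem applies when this codimension is at least the dimension and the image is nondegenerate. Under Levin's hypotheses there need be no map to a torus, and even a product of punctured lines is degenerate. Some degenerate toric situations were treated by Amoroso, Masser and Zannier \cite{AMZ} using Thue's method. These two works are the closest in spirit to ours.

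We show here that an additive condition suffices for Levin's degeneracy theorem in its full generality, with the same effectivity and uniformity. The results are stated in the next section. The main difficulty is that the heights attached to the different divisors may have completely different orders of magnitude, so that no finite list of auxiliary functions is adapted to all points. In Section \ref{saux} we construct auxiliary functions for arbitrary heights. We use them in a Thue--Siegel argument in Section \ref{sthue}, and we finish the proof in Section \ref{sproof}. The last section gives examples which limit any further improvement.

\section{An additive Runge condition}
Let $X$ be a nonsingular, geometrically irreducible projective variety over a number field $K$. Let $D=\sum D_i$ be a divisor defined over $K$, where the $D_i$ are distinct prime divisors over $\overline K$. Assume that no point lies on more than $m$ of the $D_i$. Write $r(L)$ for the number of irreducible components of $D$ over $L$, and $\kappa$ for the Kodaira--Iitaka dimension. The $D_i$ \emph{intersect properly} if any $j$ of them meet in codimension at least $j$, or not at all. This holds, for instance, if $D$ has simple normal crossings.

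We use the notion of integrality of \cite{Lev}. Given a function $s(L)$ on number fields, a set $R\subset (X\setminus D)(\overline K)$ is \emph{$s(L)$-integral} if the following holds. Each $P\in R$ comes with a set $S_P$ of at most $s(K(P))$ places of $K(P)$, including the archimedean ones. For each regular function $\phi$ on $X\setminus D$ there is $c_\phi\in K^*$ such that $c_\phi\phi(P)$ is integral outside $S_P$ for all $P\in R$.

\begin{theorem}[Levin {\cite{Lev}}]\label{levin}
Suppose that $r(L)>ms(L)$ for all $L$.
\begin{itemize}
\item[(a)] If $\kappa(D_i)>0$ for all $i$, every $s(L)$-integral set lies in a computable proper closed subset of $X$.
\item[(b)] If all $D_i$ are big, there is a computable proper closed subset outside of which every $s(L)$-integral set is finite and computable.
\item[(c)] If all $D_i$ are ample, every $s(L)$-integral set is finite and computable.
\end{itemize}
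\end{theorem}

For $m\ge2$ put $\pi_m=(2/m)^2(1-2/m)^{m-2}$, with $\pi_2=1$, and
\[
c(m)=\left\lfloor \pi_m^{-1}\min\{2(m-1)^2,\,200m\}\right\rfloor .
\]
Then $c(2)=2$ and $c(3)=54$. Since $\pi_m^{-1}\le e^2m^2/4$, we have $c(m)<370m^3$. Our main result is the following.

\begin{theorem}\label{main}
Let $m\geq 2$. Part {\rm(a)} of Theorem \ref{levin} remains true if the hypothesis $r(L)>ms(L)$ is replaced by either of the following:
\begin{itemize}
\item[(1)] $r(L)>s(L)+c(m)$;
\item[(2)] the $D_i$ intersect properly and $r(L)>s(L)+200m$.
\end{itemize}
\end{theorem}

The proof also gives part (b) under the same hypotheses. By splitting $R$ into two subsets, one may use for each $L$ whichever of the old and new conditions is weaker. The next theorem shows how much room is left.

\begin{theorem}\label{sharp}
Let $m\ge2$. In each of the following cases there is a pair $(X,D)$ as above, with $r$ components $D_i$ defined over $\mathbb Q$ and satisfying $\kappa(D_i)>0$, which has a Zariski dense $s$-integral set:
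\begin{itemize}
\item[(1)] $s\ge2$ and $r=s+2m-2$, where moreover $D$ has simple normal crossings;
\item[(2)] $r=s+N(m-N)$, where $1\le N\le\min\{s,m-1\}$.
\end{itemize}
\end{theorem}

Thus for $m=2$ and every $s\ge2$, the exact condition is $r>s+2$. For properly intersecting divisors, Theorem \ref{main} is optimal apart from the factor $200$. One might expect $r>s+2m-2$ to suffice in general, but this is false: once $s\ge m/2$, the additive constant must be at least $\lfloor m^2/4\rfloor$. Taking $N=s$ also shows that Levin's bound $ms$ is asymptotically optimal for fixed $s$ as $m\to\infty$. We have not been able to close the gap between $m^2$ and $m^3$, or to decide whether $2m-2$ is the right constant for proper intersections.

\begin{remark}
The analogue of Theorem \ref{main} over $\mathbb F_q(t)$ is false. Remove the same $s$ points of $\PP^1(\mathbb F_q)$ from each factor of $(\PP^1)^m$, so that $r=ms$. The points $(t^{q^{e_1}},\ldots,t^{q^{e_m}})$ are dense and integral outside $s$ places. A proof must therefore use more than Runge's method, which works in any characteristic.
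\end{remark}

Computability has the same meaning as in \cite{Lev}: the varieties are given by equations, and the constants $c_\phi$ attached to $R$ can be computed. For a place $v$ of $L$, we let $|\cdot|_v$ extend a usual absolute value of $\mathbb Q$ and put $\|\cdot\|_v=|\cdot|_v^{[L_v:\mathbb Q_v]/[L:\mathbb Q]}$. The absolute logarithmic height is then $h(\xi)=\sum_v\log^+\|\xi\|_v$.

\section{Auxiliary functions}\label{saux}
Let $k\subset\Omega$ be fields of characteristic zero. Let $x_1,\ldots,x_r\in\Omega^*$ generate a field of transcendence degree $n\ge1$ over $k$. For $d\in\NN^r$, let $V_d$ be the $k$-span of the monomials $x^\alpha$ with $0\le\alpha\le d$. We write $\be_i$ for the standard basis vectors.

Given $I\subset\{1,\ldots,r\}$, put $u_i=1/x_i$ for $i\in I$ and $u_i=x_i$ otherwise. A \emph{chart} is a triple $(\co,I,J)$, where $J\subset I$ and $\co\subset\Omega$ is a finitely generated $k$-algebra containing all the $u_i$, such that:
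\begin{itemize}
\item for every $J'\subset J$, the ideal $(u_j:j\in J')$ is the unit ideal or has height at least $|J'|$;
\item either $\co=k[u_1,\ldots,u_r]$, or $\co$ is normal and $|J|=2$.
\end{itemize}
For $\sigma\in V_d$ put $\sigma^{(d)}=\sigma\prod_{i\in I}u_i^{d_i}\in\co$. Given positive weights $w=(w_j)_{j\in J}$, let $\fa(t)\subset\co$ be the ideal generated by the $u^\alpha$ with $\alpha\in\NN^J$ and $w\cdot\alpha\ge t$.

The first lemma bounds the number of conditions that $\fa(t)$ imposes on a space in terms of the growth of that space. Filtrations of the kind used in its proof are familiar from \cite{CZ,Aut}.

\begin{lemma}\label{count}
For each chart there is a nonzero $\delta\in\co$, equal to $1$ if $\co$ is normal and $|J|=2$, with the following property. Given $w$, $d$ and a subspace $M\subset V_d$, there are integers $\rho_\alpha\geq 0$, $\alpha\in\NN^J$, such that
\begin{equation}\label{codim}
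\dim M/\{\sigma\in M:\delta\sigma^{(d)}\in\fa(t)\}\le\sum_{w\cdot\alpha<t}\rho_\alpha
\end{equation}
for all $t$, and such that for distinct $i,j\in J$ and all $b,b',N,N'\in\NN$,
\begin{equation}\label{growth}
(N+1)(N'+1)\sum_{\alpha_i=b,\ \alpha_j=b'}\rho_\alpha\le\dim\left(M\cdot V_{N\be_i+N'\be_j}\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $u=(u_j)_{j\in J}$. If $(u)=\co$, take $\delta=1$ and $\rho_\alpha=0$. Otherwise let $\widehat\co$ be the $(u)$-adic completion. We claim that, for a suitable $\delta$, multiplication by $\delta$ on $\widehat\co$ factors $k[[u]]$-linearly through $G[[u]]$ for some $k$-vector space $G$.

If $\co$ is normal and $|J|=2$, then $u$ is a regular sequence. A $k$-linear section of $\co\to G=\co/(u)$ then gives $\widehat\co\cong G[[u]]$.

In general, lift a Noether normalization of $\co/(u)$ to a tuple $y$ of $\dim\co-|J|$ elements of $\co$. The map given by $(u,y)$ is quasi-finite along $u=0$. So $\co_0=k[u,y]$ is a polynomial ring, and its integral closure $\co_1$ in $\co$ is a finite $\co_0$-module. By Zariski's main theorem, $\operatorname{Spec}\co\to\operatorname{Spec}\co_1$ is an open immersion near $u=0$. The image of this locus is also closed, because the locus is finite over $k[y]$. Hence $\widehat\co$ is a direct factor of $\widehat\co_1$. Choose a free submodule $\co_0^g\subset\co_1$ and $0\ne\delta\in\co_0$ with $\delta\co_1\subset\co_0^g$. Completing proves the claim, with $G=k[y]^g$.

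Let $\iota:\co\to G[[u]]$ be the resulting map. If all exponents in $\iota(\phi)$ have weight at least $t$, then $\delta\phi\in\fa(t)\widehat\co$. Since $\fa(t)$ contains a power of $(u)$, it follows that $\delta\phi\in\fa(t)$.

Order $\NN^J$ by weight and then lexicographically. Filter $M$ by the least exponent in $\iota(\sigma^{(d)})$, and let $\rho_\alpha$ be the dimension of the graded piece at $\alpha$. This gives \eqref{codim}. For \eqref{growth}, lift bases of the pieces with $\alpha_i=b$ and $\alpha_j=b'$, and multiply them by the monomials of $V_{N\be_i+N'\be_j}$. This shifts the least exponents by all $\mu\be_i+\mu'\be_j$ with $0\le\mu\le N$ and $0\le\mu'\le N'$. Distinct triples $(\alpha,\mu,\mu')$ give distinct exponents, so the products are linearly independent.
\end{proof}

Put $\Theta(n)=\min\{n(n-1),100n\}$, and let $\epsilon>0$. Consider a finite family of numbers $a_{vj}\in[0,1]$, indexed by $v\in S$ and $j\in J_v\subset\{1,\ldots,r\}$. We call it \emph{$(n,\epsilon)$-large} if one of the following holds:
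\begin{itemize}
\item[(i)] $|J_v|=2$ for all $v$, and $\sum_v\prod_{j\in J_v}a_{vj}\ge\Theta(n)+\epsilon$;
\item[(ii)] $\sum_v\bigl(\sum_{j\in J_v}a_{vj}-1\bigr)\ge200n+\epsilon$.
\end{itemize}
Zero entries can always be discarded; in case (i) we discard the corresponding $v$. If $|S|\le s$, changing each entry by at most $\epsilon/(2rs)$ leaves the family $(n,\epsilon/2)$-large.

\begin{lemma}\label{aux}
There is a computable $\gamma=\gamma(n,\epsilon)>0$ with the following property. Let $h_1,\ldots,h_r>0$. Let $(\co_v,I_v,J_v)$, $v\in S$, be charts with positive weights $w_{vj}=a_{vj}h_j$, where $(a_{vj})$ is $(n,\epsilon)$-large. Then for every sufficiently large $T$ there are $d\in\NN^r$, numbers $T_v\ge0$ and a nonzero $\sigma\in V_d$ such that
\[
\sum_vT_v=T,\qquad h\cdot d\le(1-\gamma)T,\qquad\sigma^{(d)}\in\fa_v(T_v)\quad(v\in S).
\]
Here $\sigma^{(d)}$ and $\fa_v$ are formed in the chart indexed by $v$.
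\end{lemma}

\begin{proof}
It is enough to obtain $\delta_v\sigma^{(d)}\in\fa_v(T_v)$, with $\delta_v$ as in Lemma \ref{count}. Indeed, $\delta_v=\phi_v^{(N)}$ for some $N\in\NN^r$ and $\phi_v\in V_N$. Multiplying $\sigma$ by $\prod_v\phi_v$ removes the $\delta_v$ and changes $d$ by a bounded amount.

The function $\dim V_d$ is the Hilbert function of an integral subscheme of $(\PP^1_k)^r$ of dimension $n$. For $d\ge d_0$ it is a polynomial $\chi(d)$ of degree $n$. Since $\dim V_d\le\prod(d_i+1)$, this polynomial has degree at most one in each variable. Let $\psi$ be its leading form. Let $\psi_0>0$ be the maximum of $\psi$ on $\{d\in\mathbb R_{\ge0}^r:h\cdot d=1\}$, attained at $d^*$. Below, $T_0$ is a fixed multiple of $T$, and $o(1)$ refers to $T\to\infty$.

\emph{First case: {\rm(i)} holds and $\Theta(n)=n(n-1)$.} Put $g_v=\prod_ja_{vj}$ and $\Gamma=\sum g_v$. For $i\ne j$ let $\partial$ be the derivative in the direction $\be_i/h_i+\be_j/h_j$. We have $\psi(d)\le\psi_0(h\cdot d)^n$ on the positive orthant, with equality at $d^*$. Hence $0\le\partial\psi(d^*)\le2n\psi_0$. The Khovanskii--Teissier inequality for nef classes \cite[\S1.6]{Laz} says that $\psi\,\partial^2\psi\le\frac{n-1}{n}(\partial\psi)^2$. Since $\partial^2\psi=2\partial_i\partial_j\psi/(h_ih_j)$, we get
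\[
\partial_i\partial_j\psi(d^*)\le2n(n-1)h_ih_j\psi_0 .
\]

Choose $\tau>1$, depending only on $n$ and $\epsilon$, with $\tau^2n(n-1)<n(n-1)+\epsilon$. Take $d=\lceil T_0d^*\rceil+d_0$, $T_v=\tau T_0g_v/\Gamma$ and $M=V_d$. If $J_v=\{i,j\}$, letting $N,N'\to\infty$ in \eqref{growth} gives $\rho_\alpha\le\partial_i\partial_j\chi(d)$. There are $(1+o(1))T_v^2/(2g_vh_ih_j)$ exponents $\alpha$ with $w_v\cdot\alpha<T_v$. The total number of conditions is therefore at most
\[
\left(n(n-1)\tau^2/\Gamma+o(1)\right)\psi_0T_0^n<\dim V_d .
\]
As $T=\tau T_0$ and $h\cdot d=T_0+O(1)$, this case is proved.

\emph{The remaining cases.} In case (i), split $J_v$ into two singletons $J_v'$ and $J_v''$. In case (ii), put $A_v=\sum_ja_{vj}$ and discard the $v$ with $A_v\le1$, setting $T_v=0$ for them. Split each remaining $J_v$ into nonempty sets $J_v'$ and $J_v''$ on which the sums of the $a_{vj}$ differ by at most $1$. In both cases call the two sums $A_v'$ and $A_v''$, and put
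\[
g_v=\min\left\{A_v'A_v'',\sqrt{A_v'A_v''}\right\},\qquad\Gamma=\sum_vg_v,\qquad T_v=g_vT_0/25 .
\]
In case (ii) we have $A_v'A_v''\ge(A_v^2-1)/4$, so $g_v\ge(A_v-1)/2$. Thus $\Gamma\ge100n$ in both cases.

We impose the conditions one at a time, choosing the degree afresh at each step. For a system of subspaces $M_d\subset V_d$ with $M_dV_N\subset M_{d+N}$ for all $d,N\in\NN^r$, put
\[
\cp(M)=\max_d\ e^{-h\cdot d/T_0}\dim M_d .
\]
This is modelled on Gurvits' capacity of a polynomial \cite{Gur}. Fix $v$ and omit it from the notation where possible. The spaces $M_d'=\{\sigma\in M_d:\delta\sigma^{(d)}\in\fa(T_v)\}$ form another such system. We claim that for large $T_0$, uniformly in $M$,
\begin{equation}\label{step}
\cp(M')\ge e^{-0.015g_v}\cp(M).
\end{equation}

Apply Lemma \ref{count} to $M_d$, where $d$ attains $\cp(M)$. With $N=\lfloor T_0/h_i\rfloor$ and $N'=\lfloor T_0/h_j\rfloor$, maximality and \eqref{growth} give
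\begin{equation}\label{dens}
\sum_{\alpha_i=b,\ \alpha_j=b'}\rho_\alpha\le e^2h_ih_jT_0^{-2}\dim M_d .
\end{equation}
Let $t=g_v/25$ and $\varphi(z)=\max\{0,3-2z/t\}$. This function is convex, and it is at least $1$ for $z\le t$. So whenever $w\cdot\alpha<T_v$,
\[
1\le\sum_{i\in J',\,j\in J''}\frac{a_ia_j}{A'A''}\,\varphi\!\left(\frac{A'h_i\alpha_i+A''h_j\alpha_j}{T_0}\right).
\]
Multiply by $\rho_\alpha$, sum over $\alpha$, and use \eqref{codim} and \eqref{dens}. The resulting Riemann sums show that the codimension of $M_d'$ in $M_d$ is at most $\dim M_d$ times
\[
\frac{e^2+o(1)}{A'A''}\int_0^\infty z\varphi(z)\,dz=\frac{9(e^2+o(1))t^2}{8A'A''}\le\frac{9t^2}{A'A''}=0.0144\min\{g_v,1\}.
\]
This proves \eqref{step}.

Starting from $V=(V_d)$ and imposing all the conditions, we reach a system $M$ with
\[
\cp(M)\ge e^{-0.015\Gamma}\cp(V)\ge(1-o(1))e^{-0.015\Gamma}\psi_0(nT_0/e)^n .
\]
Let $d$ attain $\cp(M)$, so that $M_d\neq0$, and write $h\cdot d=nzT_0$. If $z\ge1$, then $\dim M_d\le\chi(d+d_0)\le(1+o(1))\psi_0(nzT_0)^n$. Hence $n(z-1-\log z)\le0.015\Gamma+o(1)$. Since $z-1-\log z\ge\frac34z-\log4$, we obtain
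\[
nz\le\tfrac43(n\log4+0.015\Gamma)+o(1)<0.039\Gamma .
\]
The bound $nz<0.039\Gamma$ is trivial if $z<1$. As $T=0.04\Gamma T_0$, we have $h\cdot d\le0.975T$.
\end{proof}

\section{Heights of different orders of magnitude}\label{sthue}
Let $f_1,\ldots,f_r\in K(X)$ be nonconstant. We consider points $P\in X(L)$ at which the values $\xi_i=f_i(P)$ are defined and have positive height. Put
\[
h_i=h(\xi_i),\qquad\lambda_{vi}=\log^+\|\xi_i\|_v,\qquad a_{vi}=\lambda_{vi}/h_i .
\]
Thus $\sum_va_{vi}=1$ for each $i$.

Fix a partition of $\{1,\ldots,r\}$ into nonempty blocks $B_1,\ldots,B_p$. For $\Lambda\ge1$ and $0<\omega<1$, we call $P$ \emph{$(\Lambda,\omega)$-separated} if there are numbers $H_0=1,H_1,\ldots,H_p$ with
\[
H_{\ell-1}\le\omega H_\ell,\qquad H_\ell/\Lambda\le h_i\le H_\ell\quad(i\in B_\ell).
\]

Let $Y_\ell\subset(\PP^1)^{B_1\cup\cdots\cup B_\ell}$ be the closure of the image of $X$, and let $Y_0$ be a point. Put $n_\ell=\dim Y_\ell-\dim Y_{\ell-1}$ and $n=\sum n_\ell$. We call $J\subset B_\ell$ \emph{proper} if, for every $J'\subset J$, the locus where $x_j=\infty$ for all $j\in J'$ has codimension at least $|J'|$ in $Y_\ell$. A set with at most one element is always proper.

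\begin{theorem}\label{multi}
Given $s$, $\Lambda$ and $\epsilon$, one can compute $\omega>0$ and a proper closed subset $Z\subset X$ with the following property. Let $P\in X(L)\setminus Z$ be $(\Lambda,\omega)$-separated, and let $S$ be a set of at most $s$ places of $L$. For $v\in S$, let $J_v$ be a set of indices such that every $J_v\cap B_\ell$ is proper. Then $(a_{vj})_{v\in S,\,j\in J_v}$ is not $(n,\epsilon)$-large.
\end{theorem}

The proof descends through products of subvarieties, in the manner of Faltings \cite{Fal} and R\'emond \cite{Rem}. We first collect the tools. The letter $C$ denotes computable constants, which may change from line to line, and $|\alpha|=\sum|\alpha_i|$.

\begin{lemma}[Faltings, Evertse]\label{product}
Given positive integers $z_1,\ldots,z_p$ and $\epsilon>0$, there is a computable $C$ with the following property. Let $e_1,\ldots,e_p$ be positive integers with $e_\ell\ge Ce_{\ell+1}$. Let $F\ne0$ be a polynomial over $\Qb$ of degree at most $e_\ell$ in a block $\bt_\ell$ of $z_\ell$ variables. Suppose that at an algebraic point $(\zeta_1,\ldots,\zeta_p)$ all Taylor coefficients of $F$ of index $\beta$ with $\sum|\beta_\ell|/e_\ell\le\epsilon$ vanish. Then for some $\ell$ there is a polynomial $Q(\bt_\ell)\ne0$ with
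\[
Q(\zeta_\ell)=0,\qquad\deg Q\le C,\qquad e_\ell h(Q)\le C(h(F)+e_1+\cdots+e_p).
\]
\end{lemma}

This follows from the explicit product theorem of \cite{Ev}, on enclosing a proper factor of the product variety in a hypersurface. For $p=1$, add a dummy variable and give it a value of very large height.

We say that an irreducible subvariety $W$ of a torus $\Gm^B$ has \emph{size $(\Delta,\eta)$}, where $\eta\ge1$, if the multihomogeneous prime ideal of its closure in $(\PP^1)^B$ has at most $\Delta$ generators, of degree at most $\Delta$, with coefficients of height at most $\eta$.

We use two standard facts from elimination theory. First, the degrees arising in prime decomposition, in elimination, and in Gr\"obner bases for arbitrary monomial orders are computably bounded in terms of the input degrees and the number of variables \cite{Sei,Dub}. The results of these operations are described by computable first-order formulas in the coefficients. Second, if a fixed formula $\Phi(a,b)$ in the language of fields has a solution $b$ for a given tuple $a$ over $\Qb$, then it has one with $h(b)\le C(1+h(a))$. To see this, eliminate quantifiers and choose the coordinates of $b$ in turn. Each is either a root of a nonzero polynomial whose coefficients are fixed polynomials in the preceding data, or may be taken to be a bounded integer.

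Now let $W$ have size $(\Delta,\eta)$, and let $C$ depend only on $\Delta$ and $|B|$. The components of a section of $W$ by a hypersurface of degree at most $\Delta$ and height at most $\eta$ have size $(C,C\eta)$. If $\dim W>0$, choose a transcendence basis $\bt$ among the coordinates. The other coordinates satisfy irreducible relations $G_i(\bt,x_i)=0$ of degree at most $C$ and height at most $C\eta$. The polynomial $Q_W=\prod_i\partial G_i/\partial x_i$ is nonzero at some point of $W$ of height at most $C\eta$. We need the following form of Eisenstein's theorem.

\begin{lemma}\label{eis}
Let $\zeta\in W(\Qb)$ with $Q_W(\zeta)\ne0$. Then $W$ is nonsingular at $\zeta$, with local parameters $\bt-\bt(\zeta)$. Over any number field containing the data, there are $\varrho_v\ge1$ with $\sum_v\log\varrho_v\le C(\eta+h(\zeta))$ such that the Taylor coefficients $c_{\alpha\beta}$ at $\zeta$ of every Laurent monomial $x^\alpha$ satisfy
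\[
\|c_{\alpha\beta}\|_v\le\|\zeta^\alpha\|_v\max\{1,\|2\|_v\}^{|\alpha|}\varrho_v^{|\beta|}.
\]
\end{lemma}

\begin{proof}
The first assertion is the Jacobian criterion. Put $\tau=\bt-\bt(\zeta)$ and $x_i=\zeta_i(1+y_i)$. Then $y_i=\Psi_i(\tau,y_i)$, where $\Psi_i$ is a polynomial in which the monomials $1$ and $y_i$ do not occur. It has degree at most $C$ and coefficients of height at most $C(\eta+h(\zeta))$. Let $b_v$ be the maximum of $1$ and the $v$-adic absolute values of all these coefficients, multiplied by a suitable $C$ if $v$ is archimedean. The contraction principle shows that $y_i(\tau)$ converges for $|\tau|_v<b_v^{-2}$, with $|y_i|_v<b_v^{-1}$. Thus $|1+y_i|_v^{\pm1}\le\max\{1,|2|_v\}$ on this polydisc, and Cauchy's inequality gives the result.
\end{proof}

Properness can be lost on passing to a subvariety. We therefore construct the auxiliary function on a generic product and specialize it. Choose independent generic points $(b_\ell^*,y_\ell)$ of the $Y_\ell$ over $\Qb$, where $y_\ell$ denotes the coordinates in $B_\ell$. Let $k$ be the algebraic closure of $\Qb(b_1^*,\ldots,b_p^*)$, and let $Y^*\subset\Gm^r$ be the locus of $(y_1,\ldots,y_p)$ over $k$. It has dimension $n$, and it is a product of components of the geometric generic fibres of the maps $Y_\ell\to Y_{\ell-1}$, intersected with the tori.

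A \emph{truncated box} is a set $\cA=\{\alpha\in\mathbb Z^r:\alpha'\le\alpha\le\alpha'',\ w\cdot\alpha\le t\}$ with $w\ge0$. Its \emph{span} on a subvariety of $\Gm^r$ is the space of functions spanned by the $x^\alpha$, $\alpha\in\cA$.

\begin{lemma}\label{spec}
Given $\Delta$, one can compute proper closed subsets $Y_\ell'\subset Y_\ell$ with the following property. For each $\ell$, let $W_\ell\subset\Gm^{B_\ell}$ have size $(\Delta,\eta)$ for some $\eta$, and let $b_\ell\in Y_{\ell-1}(\Qb)$ have finite coordinates. Suppose that $\{b_\ell\}\times W_\ell$ lies in $Y_\ell$ but not in $Y_\ell'$. If the spans of finitely many truncated boxes have nonzero intersection on $Y^*$, then they do on $\prod W_\ell$.
\end{lemma}

\begin{proof}
Translate a truncated box so that $\alpha'=0$, and homogenize its monomials. For a monomial order refining $w$, those of its monomials that lie outside the initial ideal form a basis of its span. So the dimension of the span is determined by the initial ideals. These are determined in turn by which sets of monomials of degree at most $C$ are linearly dependent on the variety.

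For each $\ell$, parametrize the pairs $(b,W)$ with $\{b\}\times W\subset Y_\ell$ by $b$ and the coefficients of $\Delta$ generators of the ideal of $W$. The parameters form a constructible set. Partition it into finitely many irreducible locally closed strata on which all initial ideals are constant. The initial ideals of a product are generated by those of the factors. Hence over a stratum, or a product of strata, the span of a box is a vector bundle, and the spans of the truncated boxes inside it are subbundles.

Let $(b^*,W^*)$ be the generic member of a stratum, and $y$ a generic point of $W^*$. Suppose that $(b^*,y)$ is not generic in $Y_\ell$. Then some polynomial that is nonzero on $Y_\ell$ vanishes on $\{b^*\}\times W^*$. It defines the zero section of one of our bundles, so it vanishes on every member of the stratum. We include its zero set in $Y_\ell'$.

The given pairs lie in strata of the other kind. Choose the points $(b^*,W^*,y)$ for these strata independently. We may use them to define $Y^*$. A nonzero element common to the spans on $Y^*$ does not vanish at $(y_1,\ldots,y_p)$, so it restricts to a nonzero element common to the spans on $\prod W_\ell^*$. The dimension of an intersection of subbundles is upper semicontinuous, and the lemma follows.
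\end{proof}

\begin{proof}[Proof of Theorem \ref{multi}]
Suppose that the family is $(n,\epsilon)$-large. The constants $C$ may depend on $X$, the $f_i$, $s$, $\Lambda$ and $\epsilon$, and from Step 2 onward on $\Delta$. They do not depend on $P$, $L$, $S$, $\omega$, or the parameters $\theta$ and $T$ below. We take $T$ large in terms of everything else, including $P$. The implied constants in $O(\log T)$ may depend on everything except $T$.

\emph{Step 1: the auxiliary function.} Fix an integer $g\ge2rs\Lambda/\epsilon$. For $j\in J_v\cap B_\ell$, round $\lambda_{vj}$ down to a multiple $w_{vj}$ of $H_\ell/g$. The family $(w_{vj}/h_j)$ is $(n,\epsilon/2)$-large. Discard its zero entries, and put $w_{vi}=0$ for $i\notin J_v$.

Let $I_v=\{i:\lambda_{vi}>0\}$ and $\co_v=k[u_1,\ldots,u_r]\subset k(Y^*)$. This ring is the tensor product of the rings $\co_{v\ell}=k[u_i:i\in B_\ell]$. The codimension bounds defining properness pass to the generic fibre, and codimensions add in a product. Thus $(\co_v,I_v,J_v)$ is a chart. Lemma \ref{aux} gives $\gamma$, $d$, the $T_v$ and a function $\sigma\ne0$ on $Y^*$.

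We claim that, in the chart indexed by $v$, the function $\sigma^{(d)}$ is a combination of monomials $u^\beta$ with
\begin{equation}\label{mon}
w_v\cdot\beta\ge T_v,\qquad0\le\beta_i\le CT/H_\ell\quad(i\in B_\ell).
\end{equation}

First consider one block. Let $\fp$ be the ideal of relations among the generators of $\co_{v\ell}$, and let $\fa_{v\ell}(t)$ be the weight filtration of this ring. Write $\ini(\phi)$ for the part of lowest weight of a polynomial $\phi$. Choose $\phi_b\in\fp$ such that the $\ini(\phi_b)$ form a Gr\"obner basis of $\ini(\fp)$ for a degree order. Their degrees are at most $C$, since up to scaling there are only finitely many weight vectors.

Suppose that $\phi$ represents an element of $\fa_{v\ell}(t)$ but has a term of weight less than $t$. Then $\ini(\phi)=\sum q_b\ini(\phi_b)$, with the $q_b$ homogeneous for the weight and of degree at most $\deg\phi$. Subtracting $\sum q_b\phi_b$ raises the lowest weight by at least $H_\ell/g$, and the degree by at most $C$. So an element of $\fa_{v\ell}(t)$ of degree at most $CT/H_\ell$, where $t\le T$, has a representative of degree at most $CT/H_\ell$ with all weights at least $t$.

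Now choose a basis of each $\co_{v\ell}$ adapted both to the finite filtration $\fa_{v\ell}(t)$, $0\le t\le T_v$, and to the subspace of elements of degree at most $\sum_{i\in B_\ell}d_i\le\Lambda T/H_\ell$. Expanding $\sigma^{(d)}$ in the tensor product of these bases proves the claim.

Let $\cA_v$ be the truncated box of exponents of the monomials $u^\beta\prod_{i\in I_v}x_i^{d_i}$, with $\beta$ as in \eqref{mon}. For $v\notin S$, put $\cA_v=\{0\le\alpha\le d\}$ and $T_v=0$. Then $\sigma$ lies in all the spans. Since every $u_i$ has $v$-adic absolute value at most $1$ at $\xi=(\xi_i)$, we have for all $v$
\begin{equation}\label{small}
\log\|\xi^\alpha\|_v\le\sum_id_i\lambda_{vi}-T_v\qquad(\alpha\in\cA_v).
\end{equation}

\emph{Step 2: the descent.} Write $\xi_{(\ell)}=(\xi_i)_{i\in B_\ell}$. Suppose that $\xi_{(\ell)}\in W_\ell$ for each $\ell$, where $W_\ell$ lies in the fibre of $Y_\ell\to Y_{\ell-1}$ through the image of $P$ and has size $(\Delta,\theta H_\ell)$, with $\theta\ge\omega$. Components of these fibres satisfy this with bounded $\Delta$ and $\theta=C\omega$. Assume that the images of $P$ avoid the sets $Y_\ell'$ of Lemma \ref{spec}, and that $\theta\le1/C$ for a sufficiently large $C$. No $W_\ell$ is a point, as otherwise $H_\ell/\Lambda\le C\theta H_\ell$.

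We will find an index $\ell$ and a polynomial of degree at most $C$ and height at most $C\theta H_\ell$ that vanishes at $\xi_{(\ell)}$ but not on $W_\ell$. We can then replace $W_\ell$ by a variety of smaller dimension, and $(\Delta,\theta)$ by $(C,C\theta)$. The successive values of $\Delta$ and $\theta/\omega$ can be computed in advance. For suitable $Z$ and $\omega$, the step can therefore be repeated $r+1$ times, which is absurd.

If $Q_{W_\ell}(\xi_{(\ell)})=0$ for some $\ell$, we take this polynomial. So assume otherwise. Put $W=\prod W_\ell$ and $z_\ell=\dim W_\ell$, and let $\bt_\ell$ be the chosen transcendence basis on $W_\ell$.

\emph{Step 3: a function of small height.} By Lemma \ref{spec}, the spans of the $\cA_v$ on $W$ have a common nonzero element. Put $d_i'=\lfloor\gamma T/(2rh_i)\rfloor$ and $\cA_v'=\cA_v+\{0\le\alpha\le d'\}$. Multiplying that element by monomials in the $\bt_\ell$, we see that the spans of the $\cA_v'$ meet in a space of dimension at least $C^{-1}\prod(T/H_\ell)^{z_\ell}$.

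Choose $\zeta_\ell\in W_\ell$ of height at most $C\theta H_\ell$ with $Q_{W_\ell}(\zeta_\ell)\ne0$. By B\'ezout's theorem, a Laurent polynomial of degree $e$ that is nonzero on $W_\ell$ vanishes at $\zeta_\ell$ to order at most $Ce$. Taking tensor products, we find that the functions in the sum of our spans are determined by their Taylor coefficients at $(\zeta_\ell)$ with $|\beta_\ell|\le CT/H_\ell$. In particular, each span has dimension at most $C\prod(T/H_\ell)^{z_\ell}$.

Choose a monomial basis in each of the at most $s+1$ spans. The condition that combinations of these bases all represent the same function is a linear system. Its matrix $A$ consists, up to sign, of the Taylor coefficients just mentioned and of zeros. By Lemma \ref{eis},
\[
h(A)\le\sum_\ell(CT/H_\ell)\,\theta H_\ell\le C\theta T .
\]
The Bombieri--Vaaler lemma \cite[Cor.~2.9.9]{BG} says that a system in $\nu$ unknowns, with kernel of dimension $\nu'>0$, has a nonzero solution of height at most $(\nu/\nu')(h(A)+\frac12\log\nu)$ plus a constant depending on the field. Here $\nu/\nu'\le C$, and the field is independent of $T$. We obtain a function $\sigma_1\ne0$ on $W$, written in terms of each $\cA_v'$, such that the vector of all the coefficients has height at most $C\theta T+O(\log T)$.

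\emph{Step 4: vanishing at $\xi$.} Suppose that the Taylor coefficient of $\sigma_1$ at $\xi$ of index $\beta$ is nonzero. At the places above $v$, estimate it by Lemma \ref{eis} and \eqref{small}, using the expression of $\sigma_1$ in terms of $\cA_v'$. Note that $|\alpha|\le CT/H_1\le C\theta T$ for all exponents involved. The product formula gives
\[
0\le h\cdot(d+d')-T+C\theta T+C\sum_\ell H_\ell|\beta_\ell|+O(\log T).
\]
We have $h\cdot(d+d')\le(1-\gamma/2)T$, and $\theta$ is small. Hence all coefficients with $\sum H_\ell|\beta_\ell|\le T/C$ vanish.

\emph{Step 5: the product theorem.} Let $q_i$ be the leading coefficient of $G_i$ as a polynomial in $x_i$, with $q_i=1$ if $x_i$ belongs to a transcendence basis. The function $\sigma_1$ is a polynomial of degree at most $d_i+d_i'$ in $x_i$. So $\sigma_2=\sigma_1\prod q_i^{d_i+d_i'}$ is a polynomial in the $q_i$ and the $q_ix_i$, and it is integral over $\Qb[\bt_1,\ldots,\bt_p]$. Let $F$ be its norm, a nonzero polynomial. The quotient $F/\sigma_2$ is also integral, hence regular at the nonsingular point $\xi$. Thus $F$ has the vanishing property of Step 4.

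The norm has at most $C$ factors. For $i\in B_\ell$, every conjugate of $q_ix_i$ is a root of a monic polynomial over $\Qb[\bt_\ell]$ of total degree at most $C$ and height at most $C\theta H_\ell$. Considering growth as $\bt_\ell\to\infty$ gives $\deg_{\bt_\ell}F\le e_\ell$, where $e_\ell=\lceil CT/H_\ell\rceil$. Bounding these roots on the unit polydisc at each place, and using Cauchy's inequality, gives $h(F)\le C\theta T+O(\log T)$.

Finally, $e_\ell/e_{\ell+1}\ge1/(2\theta)$ and $\sum e_\ell\le C\theta T$. Lemma \ref{product} gives a nonzero $Q(\bt_\ell)$ vanishing at $\xi_{(\ell)}$, of degree at most $C$ and height at most $C\theta H_\ell$. It does not vanish on $W_\ell$, because $\bt_\ell$ is a transcendence basis. This completes the descent.
\end{proof}

\section{Runge's method and the proof of the main theorem}\label{sproof}
In this section $E_1,\ldots,E_r$ are effective divisors on $X$ over $K$. No two have a common component, and at most $m$ pass through any point. The function $f_i$ is nonconstant and regular outside $E_i$.

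Observe that $n\le m$. Indeed, if $m+1$ of the $f_i$ were algebraically independent, some valuation of $K(X)/K$ would be negative on all of them. Its centre would lie on $m+1$ of the $E_i$.

\begin{lemma}\label{proper}
If the $E_i$ intersect properly, every $J\subset B_\ell$ is proper.
\end{lemma}

\begin{proof}
Let $\widetilde X\subset X\times Y_\ell$ be the closure of the graph, and let $W$ be a component of the locus in $\widetilde X$ where $x_j=\infty$ for all $j\in J$. Let $N\supset J$ be the set of $i\in B_1\cup\cdots\cup B_\ell$ such that $E_i$ contains the image of $W$. At the generic point of $W$, the coordinates outside $N$ are determined by the point of $X$. Hence
\[
\dim W\le(\dim X-|N|)+|N\setminus J|=\dim X-|J| .
\]
The map $\widetilde X\to Y_\ell$ is surjective, and its fibres have dimension at least $\dim X-\dim Y_\ell$. So the corresponding locus in $Y_\ell$ has codimension at least $|J|$.
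\end{proof}

Without properness, Theorem \ref{multi} still applies to pairs of indices from different blocks. Pairs within one block can be handled by Runge's method.

Embed $X$ in a projective space. For each closed point, choose a form that is nonzero there and vanishes on every $E_i$ missing the point. Finitely many of these forms $F_b$, raised to a common degree, have no common zero on $X$. Given $P$ and $v$, choose $b$ with $|F_b(P)|_v$ maximal, and put
\[
U_v=X\cap\{F_b\ne0\},\qquad N_v=\{i:E_i\cap U_v\ne\emptyset\}.
\]
Then $|N_v|\le m$. By the Nullstellensatz, each $\phi\in K[U_v]$ satisfies $\log\|\phi(P)\|_v\le C$, with $C$ computable from $\phi$ and the forms. In particular, $\lambda_{vi}\le C$ for $i\notin N_v$. The proof of the next lemma uses only this boundedness, so it also applies to any subfamily of the $E_i$, with the same sets $U_v$.

\begin{lemma}\label{single}
Given $s$, $\Lambda$ and $\epsilon$, one can compute $\omega>0$ and a proper closed subset $Z\subset X$ with the following property. If $P\notin Z$ is $(\Lambda,\omega)$-separated, then $n_\ell\ge1$ for all $\ell$. Moreover, if $S$ is a set of at most $s$ places with $N_v\subset B_\ell$ and $|N_v|=2$ for all $v\in S$, then
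\[
\sum_{v\in S}\prod_{j\in N_v}a_{vj}<\Theta(n_\ell)+\epsilon .
\]
\end{lemma}

\begin{proof}
It suffices to show that failure implies $H_\ell\le CH_{\ell-1}$ outside a computable proper closed set. Let $A$ be the $K$-algebra generated by the $f_i$ from the blocks before $B_\ell$, and let $k$ now denote its fraction field. If $n_\ell=0$, the $f_i$ with $i\in B_\ell$ are algebraic over $k$, and the bound follows. So let $n_\ell\geq 1$, and suppose that the inequality fails.

Fix an integer $g\ge4rs\Lambda/\epsilon$. Put $h_i'=\lceil gh_i/H_\ell\rceil$ for $i\in B_\ell$ and $w_{vj}=\lfloor g\lambda_{vj}/H_\ell\rfloor$ for $j\in N_v$. The family $(w_{vj}/h_j')$ is $(n_\ell,\epsilon/2)$-large. Discard the places with a zero entry.

For $N_v=\{i,j\}$, let $\co_v$ be the normalization of $K[U_v][1/f_i,1/f_j]$. It contains all the other functions $f_{i'}$, and hence $A$. Before normalization, the locus $1/f_i=1/f_j=0$ embeds in $E_i\cap E_j$. It therefore has codimension at least two, and this persists after normalization and localization. So $(\co_v\otimes_Ak,N_v,N_v)$ is a chart for the functions in the block $B_\ell$.

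Apply Lemma \ref{aux} and clear denominators from $A$. We obtain $d$, numbers $T_v$ with $\sum T_v\ge h'\cdot d+1$, and a nonzero function $\sigma$ in the $A$-span of the $f^\alpha$, $0\le\alpha\le d$, with identities
\[
\sigma^{(d)}=\sum_{w_v\cdot\beta\ge T_v}\phi_{v\beta}u^\beta,\qquad\phi_{v\beta}\in\co_v .
\]
The weights are integers, so we may round the $T_v$ up to integers. Up to relabelling $S$, there are only finitely many possibilities for $h'$, the $w_v$ and the $U_v$. For each, such data can be found by exhaustive search. Let $Z$ contain the zeros of the functions $\sigma$ and the poles of all functions occurring.

Each $\phi_{v\beta}$ is integral over $K[U_v][1/f_i,1/f_j]$, and $\lambda_{vi},\lambda_{vj}>0$. Hence $\log\|\phi_{v\beta}(P)\|_v\le C$. We estimate $\sigma(P)$ using these identities for $v\in S$, and using its expression as a polynomial elsewhere. The product formula gives
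\[
0\le\Bigl(h'\cdot d-\sum_vT_v\Bigr)H_\ell/g+CH_{\ell-1},
\]
so $H_\ell\le CH_{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P\in R$, $L=K(P)$ and $S=S_P$. There are only finitely many ways in which $D$ can decompose over $L$, so we may fix the decomposition $D=E_1+\cdots+E_r$, where $r=r(L)$. Replace $K$ by the field of definition of the $E_i$, which lies in $L$. Since $\kappa(E_i)>0$, we can choose nonconstant $f_i\in K(X)$ regular outside $E_i$. We will prove that
\begin{equation}\label{goal}
\min_ih(f_i(P))\le C\qquad\text{unless }P\in Z,
\end{equation}
where $Z$ is a computable proper closed set independent of $R$, and $C$ may depend on $R$.

This suffices. Indeed $[L:\mathbb Q]\le2|S|<2r$, so by Northcott's theorem some $f_i(P)$ lies in a computable finite set, which gives (a). If the $E_i$ are big, choose for each $i$ finitely many nonconstant functions, regular outside $E_i$, that generate $K(X)$. Apply \eqref{goal} to every choice of one function for each $i$. For some $i$, all the chosen generators then have bounded height at $P$, which gives (b).

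We first note that every point with $\min h_i$ large is suitably separated. Let $\omega(\Lambda)\in(0,1)$ be a computable function. Put $\Lambda_0=1$ and $\Lambda_{j+1}=\max\{\Lambda_j,1/\omega(\Lambda_j^r)\}$. Arrange the $h_i$ in increasing order. One of the $r$ intervals $(\Lambda_j,\Lambda_{j+1}]$, $0\le j<r$, contains no ratio of consecutive terms. Cut the sequence wherever the ratio exceeds $\Lambda_{j+1}$. If $\min h_i\ge\Lambda_r$, then $P$ is $(\Lambda,\omega(\Lambda))$-separated for this partition, with $\Lambda=\Lambda_j^r$. The same holds for any subfamily of the $f_i$.

Fix a small $\epsilon>0$, depending only on $r$ and $m$. Take $\omega(\Lambda)$ small enough for Theorem \ref{multi} and Lemma \ref{single}, with $s=r$, for all subfamilies and partitions. Let $Z$ be the union of the exceptional sets for the finitely many values $\Lambda_j^r$, together with the zeros and poles of the $f_i$.

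Suppose that $P\notin Z$ and that $\min h_i$ is large. Integrality gives $\sum_{v\notin S}\lambda_{vi}\le C$. Also $\lambda_{vi}\le C$ for $i\notin N_v$. Therefore
\begin{equation}\label{excess}
\sum_{v\in S}\Bigl(\sum_{i\in N_v}a_{vi}-1\Bigr)\ge r-|S|-\epsilon .
\end{equation}
Under hypothesis (2), the right side is at least $200n+\epsilon$. By Lemma \ref{proper}, this contradicts Theorem \ref{multi}.

Now assume (1). For numbers $a_i\in[0,1]$, Bonferroni's inequality gives
\[
0\le\prod_i(1-a_i)\le1-\sum_ia_i+\sum_{i<j}a_ia_j .
\]
So \eqref{excess} implies that the sum of $a_{vi}a_{vj}$ over all $v\in S$ and all pairs $\{i,j\}\subset N_v$ is at least $c(m)+1-\epsilon$.

Choose $B\subset\{1,\ldots,r\}$ at random, including each index independently with probability $2/m$. For a pair $\{i,j\}\subset N_v$, we have $N_v\cap B=\{i,j\}$ with probability at least $\pi_m$. Hence for some $B$,
\begin{equation}\label{lower}
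\Sigma:=\sum_{v\in S,\ |N_v\cap B|=2}\ \prod_{j\in N_v\cap B}a_{vj}\ge\pi_m(c(m)+1-\epsilon).
\end{equation}

Partition $B$ into $p$ blocks as above, and let $n\le m$ and the $n_\ell$ refer to this subfamily. By Lemma \ref{single}, the pairs inside $B_\ell$ contribute less than $\Theta(n_\ell)+\epsilon$ to $\Sigma$. By Theorem \ref{multi}, the pairs meeting two blocks contribute less than $\Theta(n)+\epsilon$. If $p=1$, there are no such pairs. If $p\ge2$, then $\sum n_\ell(n_\ell-1)\le(n-1)(n-2)$, because all $n_\ell\ge1$. In either case
\[
\Sigma\le\min\{2(m-1)^2,200m\}+(r+1)\epsilon .
\]
For small $\epsilon$ this contradicts \eqref{lower}, by the definition of $c(m)$. This proves \eqref{goal}.
\end{proof}

\section{Dense sets of integral points}
The first example uses the units of Ankeny, Brauer and Chowla \cite{ABC}. The second uses blow-ups to turn integrality into divisibility, as in \cite{CZ2}, together with the Maynard--Tao theorem \cite{May} in the following form (see \cite{BFT}). For each $s$ there is $k$ such that, if $Q\ge1$ and $b_1,\ldots,b_k$ are distinct integers for which $\prod(Qt-b_i)$ has no fixed prime divisor, then for infinitely many $t\in\NN$ at least $s$ of the numbers $Qt-b_i$ are prime.

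\begin{proof}[Proof of Theorem \ref{sharp}]
(1) On $(\PP^1)^m$, take the $s+2m-2$ divisors given by $x_1\in\{0,1,\ldots,s-2,\infty\}$ and by $x_j\in\{0,\infty\}$ for $j\ge2$. For $a\in\mathbb Z$, let $\vartheta_a$ be a root of
\[
(x-a)\prod_{i=0}^{s-2}(x-i)=1 .
\]
The field $\mathbb Q(\vartheta_a)$ has at most $s$ archimedean places, and each $\vartheta_a-i$ is a unit. The $\vartheta_a$ are distinct and of bounded degree, so only finitely many are roots of unity. The points $(\vartheta_a,\vartheta_a^{e_2},\ldots,\vartheta_a^{e_m})$, with $a,e_j\in\mathbb Z$, therefore form a dense $s$-integral set.

(2) Put $q=m-N+1\ge2$. Take $k$ as above and distinct primes $b_1,\ldots,b_k>\max\{k,q\}$. Let $c=(c_1,\ldots,c_N)$ run through tuples of positive multiples of $b_1\cdots b_k$, and put
\[
Q=\prod_{j=1}^N\prod_{\mu=1}^q(c_j-\mu).
\]
Then $Q$ is prime to every $b_i$, and $\prod(Qt-b_i)$ has no fixed prime divisor. After renumbering the $b_i$, there is a Zariski dense set of tuples $c$, for each of which infinitely many positive multiples $x$ of $Q$ make $x-b_1,\ldots,x-b_{s-1}$ all prime. Put $\beta_i=1/b_i$ for $i<s$, and $\beta_s=0$.

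Let $X_1$ be the blow-up of the projective plane, with affine coordinates $(z,y)$, at the points at infinity of the lines $z=0$ and $y=\mu z$, $1\le\mu\le q$. The functions $z$ and $y-\mu z$ define morphisms $X_1\to\PP^1$. The fibres of $y-\mu z$ over finite values are sections of $z$. Let $X_N$ be the $N$-fold fibre product of $X_1$ over the $z$-line, with coordinates $(z,y_1,\ldots,y_N)$, and let $X_0=\PP^1$. The scheme $X_N$ is integral, being flat over $\PP^1$ with integral generic fibre. Let $X\to X_N$ be a projective resolution that is functorial for smooth morphisms \cite[Ch.~3]{Kol}. Consider the functions
\[
f_{j\mu}=\frac1{y_j-\mu(z-\beta_j)}\quad(1\le j\le N,\ 1\le\mu\le q),\qquad f_i=\frac1{z-\beta_i}\quad(N<i\le s).
\]
There are $r=Nq+s-N=s+N(m-N)$ of them, and each is a morphism $X\to\PP^1$. Let $D$ be the sum of their polar divisors.

These divisors are geometrically irreducible. The polar divisor of $f_i$ is $(\PP^1)^N$. That of $f_{j\mu}$ on $X_N$ is a section of the projection $X_N\to X_{N-1}$ forgetting $y_j$, and this projection is smooth along the section. Its preimage in $X$ is therefore the resolution of $X_{N-1}$.

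For fixed $j$, two of the divisors attached to the $f_{j\mu}$ meet only over $z=\beta_j$. So at most $q+N-1=m$ components of $D$ meet over $z=\beta_j$ for $j\le N$, and at most $N+1\le m$ meet elsewhere.

For $c$ and $x$ as above, take the point $z=1/x$, $y_j=c_j(z-\beta_j)$. These points are Zariski dense. Let $S=\{\infty,x-b_1,\ldots,x-b_{s-1}\}$. The number $1/(z-\beta_i)$ equals $b_ix/(b_i-x)$ for $i<s$, and equals $x$ for $i=s$. In each case it is $Q$ times an $S$-integer. Since
\[
f_{j\mu}=\frac{1}{(c_j-\mu)(z-\beta_j)}
\]
at our point, all $r$ functions take $S$-integral values there.

Finally, these functions define a proper morphism $X\setminus D\to\mathbb A^r$. Every regular function on $X\setminus D$ is therefore integral over the algebra that they generate. Our points thus form an $s$-integral set.
\end{proof}

\end{document}
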